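\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Hunt's hypothesis and the critical order]
{On Hunt's hypothesis and the Dirichlet problem for non-local operators:
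the critical order $2d/(d+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how strong the jumps of a L\'evy process in $\Rd$ must be to
guarantee Hunt's hypothesis (H), under which the irregular boundary points of
every open set are polar. A lower bound $c|z|^{-d-\alpha}$ on the kernel near
the origin implies (H) if and only if $\alpha\ge 2d/(d+1)$. For
$1<\alpha<2d/(d+1)$, (H) fails for a pure jump martingale whose kernel is smooth
and within a power of a logarithm of the $\alpha$-stable kernel. It also fails
for an explicit driftless subordinator. These examples disprove Getoor's
conjecture. The proofs rest on two tests, valid for all L\'evy processes, which
measure how fast the spectrum of the generator approaches the imaginary axis.
We show that the exponents in both tests are optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

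Jump processes and integro-differential equations are linked through the
Dirichlet problem. Let $X$ be the L\'evy process in $\Rd$ generated by
\begin{equation}\label{E1.1}
\I f(x)=b\cdot\nabla f(x)+\int_{\Rd}
\bigl(f(x+z)-f(x)-\one_{\{|z|\le1\}}\nabla f(x)\cdot z\bigr)\,J(z)\,dz ,
\end{equation}
and let $\tau(D)$ be its exit time from a bounded open set $D$. The natural
candidate for the solution of $\I u=-f$ in $D$, $u=g$ in $D^{c}$, is
\begin{equation}\label{E1.2}
u(x)=\E_{x}\biggl[\int_{0}^{\tau(D)}f(X_{s})\,ds+g(X_{\tau(D)})\biggr].
\end{equation}
Arapostathis, Biswas and Caffarelli \cite{ABC} justify such representations in
smooth domains for stable-like operators with drift. A delicate step is to show
that the process exits immediately from a boundary point
\cite[Lemma~3.6]{ABC}. For this they take the order $\alpha$ larger than $1$,
so that the jumps outweigh the drift on small scales. They also consider kernels
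of variable order, which lie between two stable kernels with orders in $(1,2)$
\cite[Section~5.2]{ABC}.

A general open set has irregular boundary points, even for the Laplacian. The
classical theory survives because of Kellogg's theorem: these points form a
polar set, so the process never sees them. The probabilistic form of this
principle is \emph{Hunt's hypothesis} \cite{Hunt,BG}:
\[
\text{(H)}\qquad\text{every semipolar set is polar.}
\]
Under the usual duality assumptions, (H) is equivalent to the bounded maximum
principle for potentials and to several other basic principles of potential
theory; see the survey \cite{HS21}. It fails for uniform motion. About fifty
years ago Getoor conjectured that essentially all L\'evy processes satisfy (H),
the exceptions being extremely non-symmetric cases such as uniform motion (see
\cite{GR,HS12,HS21}).

Let $\psi$ be the characteristic exponent of $X$, and suppose that resolvent
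densities exist. Kanda \cite{Kanda76} and Forst \cite{Forst} proved (H) under the
sector condition $|\im\psi|\le C(1+\re\psi)$. Rao \cite{Rao88} replaced $C$ by
$h(1+\re\psi)$, for any increasing $h$ with
$\int^{\infty}\frac{d\lambda}{\lambda h(\lambda)}=\infty$, and extensions appear
in \cite{HSZ}. Glover and Rao \cite{GR} treated processes obtained by stable
subordination. Hu and Sun \cite{HS12} showed that a non-degenerate Gaussian part
implies (H), and that a subordinator satisfying (H) has no drift. Whether every
driftless subordinator satisfies (H), and whether (H) is preserved under
independent sums, are among the questions raised in this line of work
\cite{HS12,HS18,HS21}.

Our main result identifies the order at which the jumps enforce (H), whatever
the drift and the rest of the kernel may be. Set
\[
\alpha_{d}:=\frac{2d}{d+1}.
\]
Theorem~\ref{T4.1} shows that \emph{the bound $J(z)\ge c|z|^{-d-\alpha}$ near the
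origin implies \textup{(H)} if and only if $\alpha\ge\alpha_{d}$}. Thus the
familiar threshold $\alpha=1$ is correct only on the line. For
$1<\alpha<\alpha_{d}$ we find a smooth kernel with
\begin{equation}\label{E1.3}
\frac{1}{|z|^{d+\alpha}}\;\le\;J(z)\;\le\;
\frac{C\log^{N}(e+|z|^{-1})}{|z|^{d+\alpha}}
\end{equation}
for which (H) fails with $b=0$. The process is a martingale of unbounded
variation with smooth transition densities. Its kernel obeys the variable order
bounds of \cite{ABC}, with two orders as close as we wish. Yet the function
\eqref{E1.2} can miss its boundary data on a set through which the process exits
with positive probability (Corollary~\ref{C4.1}). The positive half follows from
a more general fact: every L\'evy process whose transition density is
$O(t^{-(d+1)/2})$, uniformly in space as $t\to0$, satisfies (H)
(Theorem~\ref{T4.2}).

Both halves come from a study of the numbers
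\begin{equation}\label{E1.4}
\eps_{n}:=\inf_{\xi\in\mathcal A_{n}}\frac{\re\psi(\xi)}{|\psi(\xi)|},
\qquad \mathcal A_{n}:=\bigl\{\xi\in\Rd:\,2^{n}\le|\psi(\xi)|<2^{n+1}\bigr\},
\quad n\ge1,
\end{equation}
where $\eps_{n}:=1$ if $\mathcal A_{n}$ is empty. For a process with transition
densities, Theorem~\ref{T3.1} reads
\[
\sum_{n}\eps_{n}=\infty\ \Longrightarrow\ \text{(H) holds},\qquad\qquad
\sum_{n}\sqrt{\eps_{n}}<\infty\ \Longrightarrow\ \text{(H) fails}.
\]
The first test is a modest refinement of Rao's theorem. Its proof uses the energy
method of Kanda and Rao \cite{Kanda78,Rao88}. We know of no precedent for the
second. A frequency $\xi$ with $\re\psi(\xi)\ll|\psi(\xi)|$ turns the phase
$\xi\cdot X_{t}$ into an accurate clock. Given one clock for each time scale, we
single out an isolated instant from the position of the process alone, much as
one builds a cross-section of a flow in ergodic theory. Different scales may use
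different directions, so no single direction needs to be dominated by a drift.

The gap between the two tests cannot be closed. We show in Theorem~\ref{T5.1}
that the driftless subordinator with L\'evy measure
\[
\sum_{n\ge1}2^{n}n^{\gamma}\,\delta_{(n!)^{-\gamma}},\qquad\gamma=1,2,3,\dotsc,
\]
has $\eps_{n}\asymp n^{-\gamma}$, satisfies (H) for $\gamma\le2$, and violates
(H) for $\gamma\ge3$. The theorem covers all real $\gamma>0$. Getoor's conjecture
is an informal statement, and the examples above refute every version of it that
includes driftless subordinators or kernels satisfying \eqref{E1.3}. We treat
only translation invariant operators.

Section~\ref{S2} collects the definitions and a standard reduction.
The two tests are proved in Section~\ref{S3}. Section~\ref{S4} deals with the
critical order and the Dirichlet problem, and Section~\ref{S5} with
subordinators and the optimality of the tests.

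\subsection{Notation}
We write $B_{r}$ for the open ball of radius $r$ about the origin, $|A|$ for the
Lebesgue measure of $A$, and $\hat\mu(\xi)=\int e^{-i\xi\cdot x}\mu(dx)$. Hitting
and exit times are
\[
T_{A}:=\inf\{t>0:X_{t}\in A\},\qquad \tau(D):=\inf\{t\ge0:X_{t}\notin D\}.
\]
Positive constants $c$ and $C$ may change from line to line, and $a\asymp b$
means $cb\le a\le Cb$.

\section{Preliminaries}\label{S2}

Let $Y$ be an arbitrary L\'evy process in $\Rd$ with $Y_{0}=0$. Then
$\E e^{i\xi\cdot Y_{t}}=e^{-t\psi(\xi)}$, where
\[
\psi(\xi)=-ib\cdot\xi+\tfrac12\,\xi\cdot Q\xi
+\int\bigl(1-e^{i\xi\cdot z}+i\xi\cdot z\,\one_{\{|z|\le1\}}\bigr)\,\nu(dz).
\]
The operator \eqref{E1.1} corresponds to $Q=0$ and $\nu(dz)=J(z)\,dz$. Under
$\Prob_{x}$ we have $X=x+Y$. We let $\bP$ be the product of Lebesgue measure in
$x$ and the law of $Y$, and $\bE$ the corresponding integral.

The identities
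\begin{align*}
\psi(\xi)+\psi(h)-\psi(\xi+h)&=-\xi\cdot Qh
+\int(1-e^{i\xi\cdot z})(1-e^{ih\cdot z})\,\nu(dz),\\
\psi(\xi+h)+\psi(\xi-h)-2\psi(\xi)&=h\cdot Qh
+2\int e^{i\xi\cdot z}(1-\cos h\cdot z)\,\nu(dz),
\end{align*}
together with the Cauchy--Schwarz inequality, give
\begin{align}
|\psi(\xi+h)-\psi(\xi)-\psi(h)|&\le2\sqrt{\re\psi(\xi)\,\re\psi(h)},\label{E2.1}\\
|\psi(\xi+h)+\psi(\xi-h)-2\psi(\xi)|&\le2\re\psi(h).\label{E2.2}
\end{align}

A nearly Borel set $A$ is \emph{thin} if $\Prob_{x}(T_{A}=0)=0$ for all $x$, and
\emph{semipolar} if it is contained in a countable union of thin sets. It is
\emph{polar} if $\Prob_{x}(T_{A}<\infty)=0$ for all $x$, and \emph{essentially
polar} if $\bP(T_{A}<\infty)=0$. We use the following version of (H):
\[
(\mathrm H_{0})\qquad\text{every semipolar set is essentially polar.}
\]
Clearly (H) implies $(\mathrm H_{0})$. If $Y_{t}$ has a density for each $t>0$,
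then essentially polar sets are polar by the Markov property, so the two
hypotheses coincide.

\begin{definition}
A \emph{gate} is a compact set $F$ which is not essentially polar and satisfies
$\sup_{x\in F}\E_{x}[e^{-T_{F}}]<1$.
\end{definition}

\begin{lemma}\label{L2.1}
Hypothesis $(\mathrm H_{0})$ fails if and only if there is a gate. A gate exists
whenever there is a closed set $K$ such that $\{t>0:X_{t}\in K\}$ has an isolated
point on an event of positive $\bP$-measure.
\end{lemma}

\begin{proof}
A gate is thin, by the zero-one law and the right continuity of the paths. So
its existence contradicts $(\mathrm H_{0})$.

If $(\mathrm H_{0})$ fails, let $K$ be a thin set which is not essentially polar.
Then
\[
K':=\{x\in K:\E_{x}[e^{-T_{K}}]<1\}
\]
equals $K$. If instead $K$ is as in the second assertion, an isolated visit is
the first visit after some rational time. By the strong Markov property it takes
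place in $K'$ almost surely. In both cases $K'$ is not essentially polar.

Hence one of the sets $\{x\in K:\E_{x}[e^{-T_{K}}]\le1-\frac1n\}$ is not
essentially polar. This set is nearly Borel. For a given initial law, the hitting
time of a nearly Borel set is almost surely the decreasing limit of the hitting
times of compact subsets \cite[Sections~I.10 and~II.2]{BG}. Taking an initial law
equivalent to Lebesgue measure, we find a compact subset $F$ which is not
essentially polar. It is a gate because $T_{F}\ge T_{K}$.
\end{proof}

\section{Two spectral tests for Hunt's hypothesis}\label{S3}

\begin{theorem}\label{T3.1}
Let $X$ be a L\'evy process in $\Rd$, and let $\eps_{n}$ be given by
\eqref{E1.4}.
\begin{itemize}
\item[(a)] If $\sum_{n}\eps_{n}=\infty$, then $(\mathrm H_{0})$ holds.
\item[(b)] If $\sum_{n}\sqrt{\eps_{n}}<\infty$, then there is a gate. In
particular, \textup{(H)} fails.
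\end{itemize}
\end{theorem}

Put $\eta_{n}:=\sqrt{\eps_{n}}+2^{-n}$. Suppose that $\eps_{n}\to0$. Since
$\psi(-\xi)=\overline{\psi(\xi)}$, for all large $n$ we can choose
$\xi_{n}\in\mathcal A_{n}$ with
\begin{equation}\label{E3.1}
\psi(\xi_{n})=a_{n}-i\lambda_{n},\qquad 2^{n-1}\le\lambda_{n}\le2^{n+1},
\qquad 0\le a_{n}\le2^{n+1}\eta_{n}^{2}.
\end{equation}

\subsection{Construction of an isolated visit}

\begin{proof}[Proof of Theorem~\textup{\ref{T3.1}(b)}]
Keep only the indices $n=N+4j$, $j\ge1$, with $N$ large, and label them by $j$.
The periods $p_{j}:=2\pi/\lambda_{j}$ and $p_{0}:=4p_{1}$ satisfy
$4\le p_{j}/p_{j+1}\le64$. Let the phases $\omega_{j}$ be independent, uniform on
$\R/p_{j}\mathbb Z$, and independent of $X$. Define
\[
c_{j}(x):=\omega_{j}+\lambda_{j}^{-1}\,\xi_{j}\cdot x\ \in\ \R/p_{j}\mathbb Z .
\]
Let $K_{\omega}$ be the set of $x\in\Rd$ for which there are real numbers
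$s_{j}\to0$ with
\begin{equation}\label{E3.2}
s_{j}\equiv c_{j}(x)\pmod{p_{j}},\qquad |s_{j}-s_{j+1}|\le\tfrac12p_{j+1}
\qquad\text{for all }j\ge1 .
\end{equation}
Such numbers satisfy $|s_{j}|\le\frac12\sum_{i>j}p_{i}\le\frac16p_{j}$. A diagonal
argument therefore shows that $K_{\omega}$ is closed.

\emph{Step 1: a candidate time.} Fix the starting point of $X$, and set
$t_{0}:=p_{0}/2$. Recursively, let $u_{j}$ be the representative of
$c_{j}(X_{t_{j-1}})$ in $[-p_{j}/2,p_{j}/2)$, and let $t_{j}:=t_{j-1}-u_{j}$. The
intervals $I_{j}:=[t_{j}-p_{j}/2,\,t_{j}+p_{j}/2]$, $j\ge0$, are nested and lie in
$[0,\infty)$. They shrink to a point $t_{\infty}$ in the interior of $I_{1}$.

Given $X$ and $\omega_{1},\dotsc,\omega_{j-1}$, the variable $u_{j}$ is uniform.
Hence the $u_{j}$ are independent, and the whole sequence $(u_{j})$ is
independent of $X$.

Let $e_{j}(t)$ be the representative in $[-p_{j}/2,p_{j}/2)$ of
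$\lambda_{j}^{-1}\xi_{j}\cdot(X_{t}-X_{t_{j-1}})-(t-t_{j-1})$. Then
\begin{equation}\label{E3.3}
c_{j}(X_{t})\equiv t-t_{j}+e_{j}(t)\pmod{p_{j}} .
\end{equation}
Set $E_{j}:=\sup_{t\in I_{j-1}}|e_{j}(t)|$.

\emph{Step 2: a good event.} The process
$M_{t}:=e^{ta_{j}}e^{i(\xi_{j}\cdot Y_{t}-\lambda_{j}t)}$ is a martingale. Since
$|M_{t}|\ge1$, we have
$|e^{i(\xi_{j}\cdot Y_{t}-\lambda_{j}t)}-1|\le|M_{t}-1|$. Doob's inequality and
\eqref{E3.1} give
\[
\E\sup_{t\le p_{j-1}}|M_{t}-1|^{2}\le4\bigl(e^{2a_{j}p_{j-1}}-1\bigr)
\le C\eta_{j}^{2}.
\]
The interval $I_{j-1}$ is independent of $X$, so we may apply this to the
increments of $X$ from its left endpoint. We obtain
$\E E_{j}\le C\eta_{j}p_{j}$. Consider the event
\[
\mathcal G:=\bigl\{|u_{j+1}|+E_{j}+E_{j+1}<\tfrac12p_{j+1}
\ \text{ for all }j\ge1\bigr\}.
\]
The pair $(E_{j},E_{j+1})$ is a function of $X,u_{1},\dotsc,u_{j}$, so it is
independent of $u_{j+1}$. Therefore, if $N$ is large,
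\[
\Prob(\mathcal G^{c})\le\sum_{j\ge1}\frac{2\,\E[E_{j}+E_{j+1}]}{p_{j+1}}
\le C\sum_{j\ge1}\eta_{j}\le\frac12 .
\]
Note that $E_{j}<p_{j}/8$ on $\mathcal G$.

\emph{Step 3: on $\mathcal G$, the only visit to $K_{\omega}$ during $I_{1}$
occurs at $t_{\infty}$.} The numbers $s_{j}:=t_{\infty}-t_{j}+e_{j}(t_{\infty})$
tend to $0$, and
\[
s_{j}-s_{j+1}=-u_{j+1}+e_{j}(t_{\infty})-e_{j+1}(t_{\infty}).
\]
By \eqref{E3.3} and the definition of $\mathcal G$, this shows that
$X_{t_{\infty}}\in K_{\omega}$.

Conversely, let $t\in I_{1}$ and $X_{t}\in K_{\omega}$, with $s_{j}$ as in
\eqref{E3.2}. We claim that
\begin{equation}\label{E3.4}
t\in I_{j}\quad\text{and}\quad s_{j}=t-t_{j}+e_{j}(t)\qquad\text{for all }j\ge1 .
\end{equation}
For $j=1$, the two sides of the equality are congruent modulo $p_{1}$ and differ
by at most $(\frac16+\frac12+\frac18)p_{1}<p_{1}$. Suppose that \eqref{E3.4} holds
for $j$. By \eqref{E3.3}, $s_{j+1}=t-t_{j+1}+e_{j+1}(t)+kp_{j+1}$ for some integer
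$k$. Thus
\[
|k|\,p_{j+1}\le|s_{j}-s_{j+1}|+|u_{j+1}|+E_{j}+E_{j+1}<p_{j+1},
\]
and so $k=0$. It follows that $|t-t_{j+1}|\le(\frac16+\frac18)p_{j+1}$, whence
$t\in I_{j+1}$. This proves \eqref{E3.4}, and therefore $t=t_{\infty}$.

For every starting point, $\mathcal G$ has probability at least $\frac12$. By
Fubini's theorem, there is an $\omega$ for which $X$ makes an isolated visit to
$K_{\omega}$ on an event of positive $\bP$-measure. Lemma~\ref{L2.1} now provides
a gate.
\end{proof}

\subsection{Two lemmas concerning the energy of a gate}

Let $F$ be a gate, and $\vartheta:=\sup_{x\in F}\E_{x}[e^{-T_{F}}]<1$. By the
strong Markov property, the successive visits $0<\tau_{1}<\tau_{2}<\dotsb$ to $F$
satisfy $\E_{x}[e^{-\tau_{k}}]\le\vartheta^{k-1}\E_{x}[e^{-T_{F}}]$. For a Borel
function $\phi$ with $|\phi(t)|\le Ce^{-t}$, and for $\re w\ge1$, put
\[
S_{\phi}(x):=\sum_{k}\phi(\tau_{k})=\sum_{t>0}\phi(t)\one_{F}(x+Y_{t}),
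\qquad U^{w}(x):=\E_{x}\sum_{k}e^{-w\tau_{k}} .
\]
Then $U^{1}$ is bounded, and the strong Markov property gives
$\E_{x}[|S_{\phi}|+|S_{\phi}|^{2}]\le C\,\E_{x}[e^{-T_{F}}]$. Moreover,
\[
|F+B_{1}|=\bE\int_{0}^{\infty}e^{-t}\one_{F+B_{1}}(X_{t})\,dt
\ge\bE[e^{-T_{F}}]\int_{0}^{\infty}e^{-t}\,\Prob(|Y_{t}|<1)\,dt .
\]
Hence $S_{\phi}\in L^{1}(\bP)\cap L^{2}(\bP)$. Also
$|F|=\bE\int_{0}^{1}\one_{F}(X_{t})\,dt=0$.

\begin{lemma}\label{L3.1}
There is a measure $\mu$ on $F$, with mass $c_{F}\in(0,\infty)$, such that almost
surely
\begin{equation}\label{E3.5}
\int_{\Rd}e^{-i\xi\cdot x}S_{\phi}(x)\,dx
=\hat\mu(\xi)\int_{0}^{\infty}\phi(t)\,e^{i\xi\cdot Y_{t}}\,dt
\qquad\text{for all }\xi .
\end{equation}
The measure $\fm(d\xi):=(2\pi)^{-d}|\hat\mu(\xi)|^{2}d\xi$ satisfies
\begin{equation}\label{E3.6}
\int\re\frac{1}{w+\psi}\,d\fm=\frac{c_{F}}{2}+\re\int U^{w}\,d\mu,
\qquad\re w\ge1 .
\end{equation}
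\end{lemma}

\begin{proof}
For each path of $Y$, define a measure $\Pi$ on $(0,\infty)\times F$ by
\[
\int G\,d\Pi:=\int_{\Rd}\sum_{t>0}G(t,x+Y_{t})\,\one_{F}(x+Y_{t})\,dx .
\]
For a Borel set $A\subset F$, the process $t\mapsto\Pi((0,t]\times A)$ is finite
and nondecreasing. The substitution $x\mapsto x-Y_{s}$ shows that its increments
are stationary and independent. It is continuous, because
$\Pi(\{t\}\times F)=|F|=0$ for every $t$. A continuous nondecreasing L\'evy
process is deterministic and linear. Consequently $\Pi=dt\otimes\mu$ almost
surely, for a deterministic finite measure $\mu$. This measure is nonzero since
$F$ is not essentially polar. The choice
$G(t,y)=\phi(t)e^{i\xi\cdot(Y_{t}-y)}$ gives \eqref{E3.5}.

Now take $\phi(t)=e^{-wt}$, and let $\lambda=\re w$. By \eqref{E3.5} and
Plancherel's theorem,
\[
\bE|S_{\phi}|^{2}
=\int\E\Bigl|\int_{0}^{\infty}e^{-wt+i\xi\cdot Y_{t}}dt\Bigr|^{2}\fm(d\xi)
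=\frac1\lambda\int\re\frac{1}{w+\psi}\,d\fm .
\]
Expanding the square instead, and using the strong Markov property, we get
\[
\bE|S_{\phi}|^{2}
=\bE\sum_{k}e^{-2\lambda\tau_{k}}\bigl(1+2\re U^{w}(X_{\tau_{k}})\bigr)
=\frac{1}{2\lambda}\int(1+2\re U^{w})\,d\mu .\qedhere
\]
\end{proof}

Taking $w$ real in \eqref{E3.6}, we find
\begin{equation}\label{E3.7}
\int\frac{\re\psi}{|1+\psi|^{2}}\,d\fm<\infty,\qquad\text{and}\qquad
\fm(|\psi|\le\lambda)\le C\lambda\quad\text{for }\lambda\ge1 .
\end{equation}

\begin{lemma}\label{L3.2}
Let $G$ be continuous on $\{\re\zeta\ge0\}$, with
$|G(\zeta)|\le C(1+|\zeta|)^{-2}$. Then
\[
\lim_{t\to0}\ t\int G(t\psi)\,d\fm=\frac{c_{F}}{2\pi}\int_{\R}G(i\theta)\,d\theta .
\]
\end{lemma}

\begin{proof}
Let $\fm_{t}$ be the image of $t\fm$ under $t\psi$, for $t\le1$. By \eqref{E3.7},
$\fm_{t}(|\zeta|\le R)\le CR$ for $R\ge1$. It is therefore enough to identify the
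vague limit points of $\fm_{t}$. Fix $w$ with $\re w>0$. Since $U^{w/t}\to0$
boundedly, \eqref{E3.6} gives
$\int\re\frac{1}{w+\zeta}\,d\fm_{t}\to c_{F}/2$. By \eqref{E3.7} and dominated
convergence,
\[
\int\frac{\re\zeta}{|w+\zeta|^{2}}\,d\fm_{t}
\le C(w)\int\frac{\re\psi}{|t^{-1}+\psi|^{2}}\,d\fm\longrightarrow0 .
\]
So every limit point $\fm_{0}$ is carried by the imaginary axis, and satisfies
$\int\frac{\re w}{|w+\zeta|^{2}}\,d\fm_{0}=c_{F}/2$ for all such $w$. A measure on
a line is determined by its Poisson integral. Hence
$\fm_{0}=\frac{c_{F}}{2\pi}\,d\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{T3.1}(a)}]
If $(\mathrm H_{0})$ fails, there is a gate. Lemma~\ref{L3.2}, applied to a
function supported in $\{1<|\zeta|<2\}$, gives $\fm(\mathcal A_{n})\ge c2^{n}$ for
large $n$. For these $n$,
\[
\int_{\mathcal A_{n}}\frac{\re\psi}{|1+\psi|^{2}}\,d\fm\ge c\,\eps_{n}.
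\]
By \eqref{E3.7}, we conclude that $\sum_{n}\eps_{n}<\infty$.
\end{proof}

\section{The critical order and the Dirichlet problem}\label{S4}

Recall that $\alpha_{d}=2d/(d+1)$. The main result of the paper is the following.

\begin{theorem}\label{T4.1}
Let $d\ge1$ and $\alpha\in(0,2)$.
\begin{itemize}
\item[(a)] If $\alpha\ge\alpha_{d}$, then \textup{(H)} holds for every L\'evy
process in $\Rd$ whose L\'evy measure satisfies $\nu(dz)\ge c|z|^{-d-\alpha}dz$
in a neighborhood of the origin.
\item[(b)] If $1<\alpha<\alpha_{d}$, there is a kernel
$J\in C^{\infty}(\Rd\setminus\{0\})$ which satisfies \eqref{E1.3} for some
constants $C$ and $N$, and equals $|z|^{-d-\alpha}$ outside $B_{1}$, such that
the process generated by \eqref{E1.1} with $b=0$ has a gate.
\end{itemize}
Consequently, the conclusion of \textup{(a)} is valid if and only if
$\alpha\ge\alpha_{d}$.
\end{theorem}

We deduce part (a) from the next theorem.

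\begin{theorem}\label{T4.2}
A L\'evy process in $\Rd$ satisfies \textup{(H)} provided that
\begin{equation}\label{E4.1}
\liminf_{t\to0}\ t^{(d+1)/2}\int_{\Rd}e^{-t\re\psi(\xi)}\,d\xi<\infty .
\end{equation}
In particular, \textup{(H)} holds if the transition densities satisfy
$\sup_{x}p_{t}(x)\le Ct^{-(d+1)/2}$ for $t\le1$.
\end{theorem}

\subsection{A lower bound on the heat kernel}

In this subsection we assume that $\sum_{n}\eps_{n}<\infty$, and we show that
\eqref{E4.1} fails. The dilation $\xi\mapsto2\xi$ multiplies volume by $2^{d}$ and
$\re\psi$ by at most $4$. It roughly doubles $\im\psi$. Translations by the
frequencies \eqref{E3.1} double the range of $\im\psi$ once more, at almost no
cost in $\re\psi$, and this yields the factor $2^{d+1}$. To reach the endpoint
$\alpha=\alpha_{d}$ we must keep the errors summable.

\begin{lemma}\label{L4.1}
Define $\delta(\lambda):=\inf_{\xi}|\psi(\xi)-i\lambda|$ and
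$\delta^{*}(\lambda):=\sup_{|\lambda'|\le\lambda}\delta(\lambda')$. Then
$\delta^{*}(k\lambda)\le k^{2}\delta^{*}(\lambda)$ for $k\in\mathbb N$, and
$\sum_{n}2^{-n}\delta^{*}(2^{n})<\infty$.
\end{lemma}

\begin{proof}
By \eqref{E2.1}, the function $(\xi,\lambda)\mapsto|\psi(\xi)-i\lambda|^{1/2}$ is
subadditive. So $\sqrt\delta$ is even and subadditive, which gives the first
assertion. With the notation of \eqref{E3.1}, $\delta(\lambda_{n})\le a_{n}$. Any
$\lambda$ with $|\lambda|\le2^{n+1}$ can be written as $k\lambda_{n}+\lambda'$,
where $k$ is an integer, $|k|\le4$, and $|\lambda'|\le2^{n}$. Therefore
$x_{n}:=(2^{-n}\delta^{*}(2^{n}))^{1/2}$ satisfies
$x_{n+1}\le x_{n}/\sqrt2+4\eta_{n}$ for large $n$. Since $x_{n}\le1$ and
$(\eta_{n})\in\ell^{2}$, we get $(x_{n})\in\ell^{2}$.
\end{proof}

Let $\sigma(t):=t\,(\delta^{*}(1/t)+1)$. By Lemma~\ref{L4.1}, $\sigma(t)\to0$ as
$t\to0$, and $\sum_{n}\sigma(4^{-n})<\infty$. For fixed $t$, by selecting from a
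countable dense set, we obtain an odd measurable map $w\mapsto h_{w}$ from $\R$ to
$\Rd$ such that
\begin{equation}\label{E4.2}
|t\psi(h_{w})-iw|\le\rho_{w}:=(1+|w|)^{2}\sigma(t).
\end{equation}
For $A\ge0$ and $u\in\R$ put $V(A+iu):=3(A+A^{2})+u^{2}$, and define
\[
Z(t):=\int_{\Rd}e^{-V(t\psi(\xi))}\,d\xi\in(0,\infty].
\]
The function $Z$ is nonincreasing.

\begin{lemma}\label{L4.2}
There is an absolute constant $C_{1}$ such that, whenever $\sigma=\sigma(t)\le1$,
\[
Z(t/4)\ge2^{d+1}e^{-C_{1}\sigma}\,Z\bigl((1+C_{1}\sigma)t\bigr).
\]
\end{lemma}

\begin{proof}
Write $t\psi=A+iu$, and set $A'(\xi):=\frac14A(2\xi)$. Then
\begin{align*}
\Delta(\xi)&:=A(\xi)-A'(\xi)=\frac t2\int(1-\cos\xi\cdot z)^{2}\,\nu(dz),\\
\kappa(\xi)&:=\tfrac12u(2\xi)-u(\xi)
=t\int\sin(\xi\cdot z)\,(1-\cos\xi\cdot z)\,\nu(dz).
\end{align*}
Thus $0\le\Delta\le A$ and $\kappa^{2}\le4A\Delta$. The function
$k(x)=\sin x\,(1-\cos x)$ satisfies $|k'(x)|\le3(1-\cos x)$ and $|k''|\le3$. We
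reduce $h\cdot z$ modulo $2\pi$ to $[-\pi,\pi)$ and use Taylor's formula and the
Cauchy--Schwarz inequality. This gives
\begin{equation}\label{E4.3}
|\kappa(\xi+h)-\kappa(\xi)|\le C\bigl(\sqrt{\Delta(\xi)A(h)}+A(h)\bigr).
\end{equation}

Since $\frac t4\psi(2\xi)=A'+\frac i2(u+\kappa)$, a change of variables yields
\[
Z(t/4)=2^{d}\int e^{-3(A'+A'^{2})}\,e^{-(u+\kappa)^{2}/4}\,d\xi .
\]
Insert the identity
\[
e^{-(u+\kappa)^{2}/4}=\frac{2}{\sqrt{3\pi}}\int_{\R}
e^{-(u-w)^{2}}e^{-(\kappa+w)^{2}/3}\,dw ,
\]
and for each $w$ replace $\xi$ by $\xi+h_{w}$. We write
$f_{w}(\xi):=f(\xi+h_{w})$, and $\langle\,\cdot\,\rangle$ for the average in $w$
with respect to the probability measure $(3\pi)^{-1/2}e^{-w^{2}/3}dw$. By Jensen's
inequality,
\begin{equation}\label{E4.4}
Z(t/4)=2^{d+1}\int\langle e^{-\mathcal E_{w}}\rangle\,d\xi
\ge2^{d+1}\int e^{-\langle\mathcal E_{w}\rangle}\,d\xi ,
\end{equation}
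where
\[
\mathcal E_{w}:=3\bigl(A'_{w}+(A'_{w})^{2}\bigr)+(u_{w}-w)^{2}
+\tfrac13(\kappa_{w}^{2}+2w\kappa_{w}).
\]

We apply \eqref{E2.1} and \eqref{E2.2} to the exponents $t\psi$ and
$\frac t4\psi(2\,\cdot)$. Using \eqref{E4.2}, the bounds
$A'(h_{w})\le A(h_{w})\le\rho_{w}$, and the oddness of $w\mapsto h_{w}$, we obtain
\begin{gather*}
|A'_{w}-A'|+|u_{w}-w-u|\le2\rho_{w}+4\sqrt{A\rho_{w}},\\
|\langle A'_{w}-A'\rangle|+|\langle u_{w}-w-u\rangle|
\le2\langle\rho_{w}\rangle\le C\sigma .
\end{gather*}
Expanding the squares gives
\[
\bigl\langle3\bigl(A'_{w}+(A'_{w})^{2}\bigr)+(u_{w}-w)^{2}\bigr\rangle
\le3(A'+A'^{2})+u^{2}+C\sigma(1+A+|u|).
\]
By \eqref{E4.3},
\[
\langle\kappa_{w}^{2}\rangle\le8A\Delta+C\sigma(1+A),\qquad
2|\langle w\kappa_{w}\rangle|=2|\langle w(\kappa_{w}-\kappa)\rangle|
\le\Delta+C\sigma .
\]
The terms containing $\Delta$ are absorbed, because
$A'+A'^{2}\le A+A^{2}-(1+A)\Delta$. Hence
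\[
\langle\mathcal E_{w}\rangle\le V(t\psi)+C\sigma(1+A+|u|)
\le(1+C_{1}\sigma)V(t\psi)+C_{1}\sigma .
\]
As $sV(\zeta)\le V(s\zeta)$ for $s\ge1$, the lemma follows from \eqref{E4.4}.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{T4.2}}]
By \eqref{E4.1}, $e^{-t\psi}$ is integrable for every $t>0$, so transition
densities exist. Suppose that (H) fails. Then $\sum_{n}\eps_{n}<\infty$ by
Theorem~\ref{T3.1}(a), and the two preceding lemmas apply.

Let $\sigma_{n}:=2\sigma(4^{-n})$. This is a summable sequence, and
$\sigma(t)\le\sigma_{n}$ for $t\in[4^{-n},2\cdot4^{-n}]$. Define
$t_{n}:=4^{-n}\prod_{k\ge n}(1+C_{1}\sigma_{k})$. For large $n$ the number
$4t_{n+1}$ lies in the above interval, and Lemma~\ref{L4.2} gives
$Z(t_{n+1})\ge2^{d+1}e^{-C_{1}\sigma_{n}}Z(t_{n})$. By iteration and monotonicity,
\begin{equation}\label{E4.5}
Z(t)\ge c\,t^{-(d+1)/2}\qquad\text{for small }t .
\end{equation}

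Fix $L>0$, and take $t$ so small that $\rho_{w}\le1$ for $|w|\le L$. In the
notation of Lemma~\ref{L4.2}, inequality \eqref{E2.1} gives $A_{w}\le2A+2$ and
$(u_{w}-w)^{2}\le3(u^{2}+1+4A)$ for these $w$. Thus
$A_{w}+\frac1{12}(u_{w}-w)^{2}\le V(t\psi)+3$. Translating by $h_{w}$ again, we get
\[
\sqrt{12\pi}\int e^{-A}\,d\xi=\int_{\R}\int e^{-A-(u-w)^{2}/12}\,d\xi\,dw
\ge2Le^{-3}Z(t).
\]
Since $L$ is arbitrary, this and \eqref{E4.5} contradict \eqref{E4.1}. The last
assertion of the theorem follows from
$\int e^{-2t\re\psi}d\xi=(2\pi)^{d}\int p_{t}^{2}\,dx\le(2\pi)^{d}\sup p_{t}$.
\end{proof}

\subsection{A class of kernels of almost constant order}

To prove Theorem~\ref{T4.1}(b) we add to the stable kernel a sequence of bumps,
which point along the coordinate axes in turn. The compensator of each bump acts
as a drift over a limited range of time scales. When $\alpha<\alpha_{d}$, these
ranges cover all small scales.

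\begin{proof}[Proof of Theorem~\textup{\ref{T4.1}}]
In case (a) we have $\re\psi(\xi)\ge c|\xi|^{\alpha}$ for $|\xi|\ge1$. So
$\int e^{-t\re\psi}d\xi\le Ct^{-d/\alpha}$ for $t\le1$. Since
$d/\alpha\le(d+1)/2$, Theorem~\ref{T4.2} applies.

We turn to (b). As $1<\alpha<\alpha_{d}$, we can fix $\beta$ with
\[
\beta\ge6,\qquad\beta(\alpha-1)\ge3,\qquad\beta\bigl(2d-(d+1)\alpha\bigr)\ge6 .
\]
Extend the standard basis $e_{1},\dotsc,e_{d}$ periodically by $e_{k+d}=e_{k}$.
For $k\ge2$ put
\[
r_{k}:=(k!)^{-\beta},\qquad s_{k}:=k^{-2\beta}r_{k},\qquad
R_{k}:=k^{3\beta}r_{k}^{-\alpha}.
\]
Let $\chi$ be a smooth, even probability density supported in $B_{1}$, and define
\[
J(z):=\frac{1}{|z|^{d+\alpha}}
+\sum_{k\ge2}\frac{R_{k}}{s_{k}^{d}}\,\chi\Bigl(\frac{z-r_{k}e_{k}}{s_{k}}\Bigr).
\]
The bumps have disjoint supports in $B_{1}$. On the $k$-th support we have
$|z|\asymp r_{k}$ and $k\le C\log|z|^{-1}$. So \eqref{E1.3} holds with
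$N=(3+2d)\beta$. For $b=0$ the exponent is
\begin{equation}\label{E4.6}
\psi(\xi)=c_{0}|\xi|^{\alpha}+\sum_{l\ge2}R_{l}
\Bigl(1-e^{ir_{l}\xi\cdot e_{l}}\,\hat\chi(s_{l}\xi)+ir_{l}\,\xi\cdot e_{l}\Bigr).
\end{equation}

Let $k$ be large and $k^{3}R_{k}\le\lambda<(k+1)^{3}R_{k+1}$. Set
$\varsigma:=\lambda/R_{k}$, so that $k^{3}\le\varsigma\le Ck^{3+\alpha\beta}$, and
take $\xi:=(\varsigma/r_{k})e_{k}$. We claim that
\begin{equation}\label{E4.7}
|\psi(\xi)-i\lambda|\le Ck^{-3}\lambda .
\end{equation}
The stable term in \eqref{E4.6} equals
$c_{0}\lambda\varsigma^{\alpha-1}k^{-3\beta}\le C\lambda k^{3-\beta}$. The sum of
the terms with $l\le k$ differs from $i\lambda$ by at most
\[
2\sum_{l\le k}R_{l}+|\xi|\sum_{l<k}R_{l}r_{l}
\le C\lambda\bigl(\varsigma^{-1}+k^{-\beta(\alpha-1)}\bigr).
\]
For $l>k$, the $l$-th term has modulus at most
$R_{l}\bigl(r_{l}^{2}(\xi\cdot e_{l})^{2}+s_{l}^{2}|\xi|^{2}\bigr)$. We have
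$\xi\cdot e_{l}=0$ for $k<l<k+d$, and this is where the dimension enters. These
terms therefore add up to at most
\begin{align*}
|\xi|^{2}\sum_{l\ge k+d}R_{l}r_{l}^{2}+k^{-4\beta}|\xi|^{2}\sum_{l>k}R_{l}r_{l}^{2}
&\le C\lambda\varsigma\bigl(k^{-d\beta(2-\alpha)}+k^{-4\beta}\bigr)\\
&\le C\lambda\bigl(k^{3-\beta(2d-(d+1)\alpha)}+k^{3-2\beta}\bigr).
\end{align*}
By the choice of $\beta$, this proves \eqref{E4.7}.

Taking $\lambda=\frac32\,2^{n}$ in \eqref{E4.7}, we get $\eps_{n}\le Ck^{-3}$. Each
$k$ corresponds to at most $C\log k$ values of $n$. Since
$\sum_{k}k^{-3/2}\log k<\infty$, Theorem~\ref{T3.1}(b) provides a gate.

For $d\ge2$, the last assertion of the theorem follows from (b), applied with an
order in $(\max\{\alpha,1\},\alpha_{d})$. For $d=1$ and $\alpha<1$, take a
symmetric $\alpha$-stable process plus a nonzero drift. For a real L\'evy process
of bounded variation with nonzero drift, points are thin and not polar
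\cite{Kesten,Bretagnolle}.
\end{proof}

\begin{example}
Let $d=2$ and $1<\alpha<\frac43$. In \eqref{E4.6}, replace $|\xi|^{\alpha}$ by
$|\xi_{1}|^{\alpha}+|\xi_{2}|^{\alpha}$ and $\hat\chi$ by $1$. The proof of
\eqref{E4.7} is unchanged, so the resulting process violates (H). Its two
coordinates are independent, and each satisfies (H) by Theorem~\ref{T4.1}(a).
Thus (H) is not preserved under independent products.
\end{example}

\subsection{Boundary values of the probabilistic solution}

\begin{corollary}\label{C4.1}
\begin{itemize}
\item[(a)] Let $X$ be as in Theorem~\textup{\ref{T4.1}(a)}. For every bounded open
set $D$ there is a polar set $P\subset\partial D$ with the following property.
For all bounded Borel $f$ and all $g\in C_{b}(\Rd)$, the function \eqref{E1.2}
satisfies $u(x)\to g(y)$ as $D\ni x\to y\in\partial D\setminus P$.
\item[(b)] Let $X$ be as in Theorem~\textup{\ref{T4.1}(b)}. There are a bounded
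open set $D$ and a compact set $F\subset\partial D$ such that
$\Prob_{x}(X_{\tau(D)}\in F)>0$ for a set of $x\in D$ of positive measure, while
\[
\limsup_{D\ni x\to y}\ \E_{x}[\tau(D)]>0\qquad\text{for every }y\in F .
\]
\end{itemize}
\end{corollary}

\begin{proof}
In both cases $\sup_{x}\Prob_{x}(\tau(D)>t)<1$ for large $t$, so the Markov
property gives $\sup_{x}\E_{x}[\tau(D)^{2}]<\infty$.

(a) The set $P:=\{y\in\partial D:\Prob_{y}(T_{D^{c}}=0)=0\}$ is semipolar
\cite[Section~II.3]{BG}, hence polar. Since $X$ has transition densities, the map
$x\mapsto\Prob_{x}(X_{r}\in D\text{ for }s<r\le t)$ is continuous when $0<s<t$.
At $y\in\partial D\setminus P$ its value tends to $0$ as $s\to0$. Hence
$\Prob_{x}(\tau(D)>t)\to0$ as $x\to y$, for each $t>0$. The claim follows from
the moment bound and the right continuity of $Y$.

(b) Let $F$ be a gate, and $D:=B_{R}\setminus F$ with $R$ large. Then
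$F\subset\partial D$, since $|F|=0$. The first assertion holds because $F$ is not
essentially polar. For $y\in F$ we have $\Prob_{y}(T_{D^{c}}>0)=1$, so
$\Prob_{y}(T_{D^{c}}>2t)\ge\frac12$ for some $t>0$. By the Markov property, the
bounded function $v(x):=\E_{x}[\tau(D)]$, which vanishes on $D^{c}$, satisfies
$\E_{y}[v(X_{s})]\ge t/2$ for $0<s<t$. Now let $s\to0$.
\end{proof}

\section{Driftless subordinators and optimality of the tests}\label{S5}

For $\gamma>0$ and $n\ge1$, we now set
\[
q_{n}:=\lceil n^{\gamma}\rceil,\qquad r_{n}:=(q_{1}\dotsm q_{n})^{-1},\qquad
R_{n}:=2^{n}q_{n}.
\]
Since $\sum_{n}R_{n}r_{n}<\infty$, there is a driftless subordinator $X^{\gamma}$
with exponent $\psi(\xi)=\sum_{n}R_{n}(1-e^{ir_{n}\xi})$.

\begin{theorem}\label{T5.1}
The subordinator $X^{\gamma}$ has smooth transition densities, and
$\eps_{n}\asymp n^{-\gamma}$ for large $n$. It satisfies \textup{(H)} if and only
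if $\gamma\le2$.
\end{theorem}

\begin{remark}
For $\gamma>1$, consider also the exponent
\[
\psi(\xi)=-i\xi+\int_{|z|<1/2}\frac{1-\cos\xi z}{z^{2}\,|\log|z||^{\gamma}}\,dz .
\]
Here $\re\psi(\xi)\asymp|\xi|(\log|\xi|)^{-\gamma}$ at infinity, so again
$\eps_{n}\asymp n^{-\gamma}$. The process has bounded variation and drift $1$, and
therefore violates (H) \cite{Kesten,Bretagnolle}. Thus, among L\'evy processes with
transition densities and $\eps_{n}\asymp n^{-\gamma}$, hypothesis (H) always holds
for $\gamma\le1$, always fails for $\gamma>2$, and can either hold or fail for
each $\gamma\in(1,2]$.
\end{remark}

The range $1<\gamma\le2$ lies beyond Theorem~\ref{T3.1}(a). We handle it with a
further criterion, in which the displacement of the process is divided into steps
no larger than its fluctuations. The gain of a square root resembles the relation
between the Cheeger constant and the spectral gap.

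\begin{proposition}\label{P5.1}
Let $X$ be a L\'evy process in $\Rd$. Suppose there is a constant $C_{0}$ such
that for every large integer $j$, and $t=2^{-j}$, there are
$z_{1},\dotsc,z_{j}\in\Rd$, with sum $z$, which satisfy
\begin{equation}\label{E5.1}
1-\cos\xi\cdot z_{k}\le C_{0}\,t\re\psi(\xi),\qquad
\E\bigl[1-\cos\xi\cdot(Y_{t}-z)\bigr]\le C_{0}\,t\re\psi(\xi)
\end{equation}
for all $k$ and all $\xi$. Then $(\mathrm H_{0})$ holds.
\end{proposition}

\begin{proof}
Suppose that $F$ is a gate, and let $\fm$ be as in Lemma~\ref{L3.1}. Fix a large
$j$, and put $t:=2^{-j}$, $T:=j^{2}t$, and $y_{k}:=z_{1}+\dotsb+z_{k}$, with
$y_{0}:=0$. We show that translating the path by $z_{k}$ hardly moves its visits
to $F$, whereas translating it by $z$ moves them by about $t$.

\emph{Step 1: correlations.} Let $\mathcal N_{x}$ be the counting measure of
$\{s>0:x+Y_{s}\in F\}$. Let $\varrho$ be the law of the difference of two
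independent copies of $Y_{t/2}$, so that $\hat\varrho=e^{-t\re\psi}$. Define
$\mathcal M_{x}:=\int\mathcal N_{x+y}\,\varrho(dy)$.

The measure $\bE[\mathcal M_{x}(ds)\mathcal M_{x+y}(ds')]$ on $(0,\infty)^{2}$ is
finite on bounded sets. It is invariant under diagonal shifts, as one sees from
the substitution $x\mapsto x-Y_{v}$, $v>0$. So it has the form $ds\,g_{y}(dr)$,
where $r=s'-s$ and $g_{y}$ is a locally finite measure on $\R$. Let $g$ be the
analogous measure for $\bE[\mathcal N_{x}(ds)\mathcal N_{x}(ds')]$. It does not
depend on $j$.

For $a>0$ set $\Lambda_{a}(r):=(1-|r|/a)^{+}$ and
\[
\Psi_{a}(\zeta):=2\re\int_{0}^{\infty}\Lambda_{a}(r)e^{-r\zeta}\,dr
=2\re\Bigl(\frac1\zeta-\frac{1-e^{-a\zeta}}{a\zeta^{2}}\Bigr).
\]
Then $\E|\int_{0}^{a}e^{i\xi\cdot Y_{s}}ds|^{2}=a\Psi_{a}(\psi(\xi))$. Plancherel's
theorem and \eqref{E3.5}, with $\phi=\one_{(0,a]}$, give
\begin{equation}\label{E5.2}
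\int\Lambda_{a}\,dg_{y}=\int e^{-2t\re\psi}\cos(\xi\cdot y)\,\Psi_{a}(\psi)\,d\fm,
\qquad\int\Lambda_{a}\,dg=\int\Psi_{a}(\psi)\,d\fm .
\end{equation}
We also have
\begin{equation}\label{E5.3}
0\le\Psi_{T}(\psi)\le\min\Bigl\{T,\frac{2\re\psi+4/T}{|\psi|^{2}}\Bigr\},\qquad
|\Psi_{T}(\psi)-\Psi_{t}(\psi)|\le\min\Bigl\{T,\frac{8}{t|\psi|^{2}}\Bigr\}.
\end{equation}

\emph{Step 2: the error term.} Define
\[
E_{j}:=\int\min\Bigl\{T^{2}\re\psi,\ \frac{\re\psi}{|\psi|^{2}},\
\frac{1}{t|\psi|^{2}}\Bigr\}\,d\fm+\int(\Lambda_{T}-\Lambda_{t})\,dg .
\]
We use the first entry of the minimum for $|\psi|\le j^{-4}2^{j}$, and the third
for $|\psi|\ge j^{4}2^{j}$. By \eqref{E3.7} and the bound
$\Lambda_{T}(r)-\Lambda_{t}(r)\le\min\{|r|/t,1\}$, we obtain
\[
E_{j}\le Cj^{-4}
+\int_{\{j^{-4}<2^{-j}|\psi|<j^{4}\}}\frac{\re\psi}{|\psi|^{2}}\,d\fm
+g\bigl(\{j^{-4}<2^{j}|r|<j^{2}\}\bigr).
\]
For any $\lambda>0$, the sum of $1/\log j$ over those $j\ge2$ with
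$j^{-4}<2^{-j}\lambda<j^{4}$ is bounded by an absolute constant. Using
\eqref{E3.7} and the local finiteness of $g$, we see that
$\sum_{j}E_{j}/\log j<\infty$. Consequently
\begin{equation}\label{E5.4}
\liminf_{j\to\infty}\ jE_{j}=0 .
\end{equation}

\emph{Step 3: chaining.} For $0\le k,l\le j$, let
$M_{k}:=\mathcal M_{x+y_{k}}((0,T])$ and
\[
W_{k,l}:=\iint_{(0,T]^{2}}\min\Bigl\{\frac{|s-s'|}{t},1\Bigr\}\,
\mathcal M_{x+y_{k}}(ds)\,\mathcal M_{x+y_{l}}(ds').
\]
We claim that
\begin{equation}\label{E5.5}
W_{0,j}\le6\sum_{k=1}^{j}\bigl(W_{k-1,k}+|M_{k}-M_{0}|^{2}\bigr).
\end{equation}
Let $\Theta:=\max_{k}|M_{k}-M_{0}|$. If $M_{0}\le2\Theta$, then
$W_{0,j}\le M_{0}M_{j}\le6\Theta^{2}$. Otherwise every $M_{k}$ lies between
$\frac12M_{0}$ and $\frac32M_{0}$. In that case we apply the triangle inequality
to independent samples from the normalized measures, and get
\[
\frac{W_{0,j}}{M_{0}M_{j}}\le\sum_{k=1}^{j}\frac{W_{k-1,k}}{M_{k-1}M_{k}}.
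\]
This proves \eqref{E5.5}.

We have $\bE W_{k,l}=T\int(1-\Lambda_{t})\Lambda_{T}\,dg_{y_{l}-y_{k}}$. Since
$T\ge2t$,
\[
\Lambda_{2t}-\Lambda_{t}\le(1-\Lambda_{t})\Lambda_{T}
\le2(\Lambda_{T}-\Lambda_{t}).
\]
By \eqref{E5.1} and the subadditivity of $\theta\mapsto|1-e^{i\theta}|$,
\[
1-e^{-2t\re\psi}\cos\xi\cdot z_{k}\le C\min\{1,t\re\psi\},\qquad
1-\cos\xi\cdot y_{k}\le C\min\{1,T\re\psi\}.
\]
Combining these bounds with \eqref{E5.2} and \eqref{E5.3}, we find
\begin{align*}
\bE W_{k-1,k}&\le2T\int(\Lambda_{T}-\Lambda_{t})\,dg
+CT\int\min\{1,t\re\psi\}\,|\Psi_{T}(\psi)-\Psi_{t}(\psi)|\,d\fm\le CTE_{j},\\
\bE|M_{k}-M_{0}|^{2}&=2T\int e^{-2t\re\psi}(1-\cos\xi\cdot y_{k})\,
\Psi_{T}(\psi)\,d\fm\le CTE_{j}.
\end{align*}
The last estimate also uses $e^{-2t\re\psi}\re\psi\le1/t$. Now \eqref{E5.5} gives
\begin{equation}\label{E5.6}
\int(\Lambda_{2t}-\Lambda_{t})\,dg_{z}\le CjE_{j}.
\end{equation}

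\emph{Step 4: the contradiction.} The function $H:=\Psi_{2}-\Psi_{1}$ satisfies
the hypothesis of Lemma~\ref{L3.2}. By \eqref{E5.2}, the left side of \eqref{E5.6}
equals
\[
t\int e^{-2t\re\psi}\cos(\xi\cdot z)\,H(t\psi)\,d\fm .
\]
The second inequality in \eqref{E5.1} implies that
$|\cos\xi\cdot z-\re e^{-t\psi}|\le C\min\{1,\sqrt{t\re\psi}\}$. The function
$\min\{1,\sqrt{\re\zeta}\}\,|H(\zeta)|$ vanishes on the imaginary axis. So by
Lemma~\ref{L3.2} we may replace $\cos\xi\cdot z$ with $\re e^{-t\psi}$, up to an
error which tends to $0$. Note that $\theta\mapsto H(i\theta)$ is the Fourier
transform of $\Lambda_{2}-\Lambda_{1}$. A second application of Lemma~\ref{L3.2}
shows that the left side of \eqref{E5.6} converges, as $j\to\infty$, to
\[
\frac{c_{F}}{2\pi}\int_{\R}H(i\theta)\cos\theta\,d\theta
=c_{F}\,(\Lambda_{2}-\Lambda_{1})(1)=\frac{c_{F}}2>0 .
\]
This contradicts \eqref{E5.4}.
\end{proof}

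\begin{proof}[Proof of Theorem~\textup{\ref{T5.1}}]
Let $\theta_{n}\in[-\pi,\pi)$ be congruent to $r_{n}\xi$ modulo $2\pi$, so that
$\re\psi(\xi)\asymp\sum_{n}R_{n}\theta_{n}^{2}$. If
$\pi/r_{n-1}\le|\xi|<\pi/r_{n}$, then $\re\psi(\xi)\ge c2^{n}/q_{n}$ and
$\log|\xi|\le Cn\log n$. Hence $\re\psi(\xi)/\log|\xi|\to\infty$, and there are
smooth transition densities.

At $\xi=2\pi/r_{n-1}$, the terms of $\psi$ with index less than $n$ vanish. The
$n$-th term is $-2\pi i\,2^{n}+O(2^{n}/q_{n})$, and the later terms add up to
$O(2^{n}/q_{n})$. As $4<2\pi<8$, we get $\eps_{n+2}\le C/q_{n}$. By
Theorem~\ref{T3.1}(b), (H) fails for $\gamma>2$.

Next let $t=2^{-j}$, and let $m\ge\sqrt{q_{j}}$ be an integer. We construct
$z_{1},\dotsc,z_{m}$ which satisfy \eqref{E5.1}, with $C_{0}$ depending only on
$\gamma$. We have $Y_{t}=\sum_{n}r_{n}N_{n}$, where the $N_{n}$ are independent
Poisson variables with means $\ell_{n}:=2^{n-j}q_{n}$. Since
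$\ell_{n+1}\ge2\ell_{n}$, we have $\sum_{n}\min\{\ell_{n},1/\ell_{n}\}\le4$. Set
$z:=\sum_{n}\lfloor\ell_{n}\rfloor r_{n}$. By the Cauchy--Schwarz inequality,
\[
\E\Bigl(\sum_{n}\theta_{n}(N_{n}-\lfloor\ell_{n}\rfloor)\Bigr)^{2}
=\sum_{n}\ell_{n}\theta_{n}^{2}
+\Bigl(\sum_{n}(\ell_{n}-\lfloor\ell_{n}\rfloor)\theta_{n}\Bigr)^{2}
\le5\sum_{n}\ell_{n}\theta_{n}^{2}\le Ct\re\psi(\xi).
\]
This gives the second inequality in \eqref{E5.1}.

The tail $\sum_{n\ge j}\lfloor\ell_{n}\rfloor r_{n}$ is at most $Cq_{j}r_{j}$.
Expanding it greedily in the units $r_{j},r_{j+1},\dotsc$, we can write
$z=\sum_{n}d_{n}r_{n}$ with nonnegative integers $d_{n}$ such that
\[
d_{n}=\lfloor\ell_{n}\rfloor\ \text{ for }n<j,\qquad d_{j}\le Cq_{j},\qquad
d_{n}<q_{n}\ \text{ for }n>j .
\]
Then $\sum_{n}d_{n}^{2}/\ell_{n}\le Cq_{j}$, and $d_{n}=0$ whenever $\ell_{n}<1$.
Split $d_{n}=\sum_{k=1}^{m}d_{n,k}$ into integers with
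$0\le d_{n,k}\le\lceil d_{n}/m\rceil$, and set $z_{k}:=\sum_{n}d_{n,k}r_{n}$. We
have
\[
\sum_{n}\frac{d_{n,k}^{2}}{\ell_{n}}\le\frac{Cq_{j}}{m^{2}}
+2\sum_{n:\,\ell_{n}\ge1}\frac1{\ell_{n}}\le C .
\]
Therefore
$1-\cos\xi z_{k}\le\frac12(\sum_{n}d_{n,k}\theta_{n})^{2}\le Ct\re\psi(\xi)$,
which is the first inequality in \eqref{E5.1}.

With $m=\lceil\sqrt{q_{j}}\rceil$, these two inequalities give
\[
|1-e^{-t\psi(\xi)}|\le\E|1-e^{i\xi Y_{t}}|\le C\sqrt{q_{j}\,t\re\psi(\xi)}.
\]
On $\mathcal A_{j-2}$ we have $\frac14\le|t\psi|<\frac12$, so the left side is
bounded below there. Hence $\eps_{j-2}\ge c/q_{j}$, and thus
$\eps_{n}\asymp n^{-\gamma}$.

Finally, if $\gamma\le2$ we may take $m=j$. Proposition~\ref{P5.1} then gives
$(\mathrm H_{0})$, and (H) follows because transition densities exist.
\end{proof}

\end{document}
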